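\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\numberwithin{equation}{section}
\newcommand{\D}{\partial\hskip-2.2mm\slash}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\head}[1]{\vskip12pt\noindent{\bf #1}}
\newcommand{\pf}[1]{\vskip8pt\noindent{\it #1}}
\newcommand{\QED}{\hfill Q.E.D.\vskip8pt}

\begin{document}

\title[Dirac equations and embedded tori]{Dirac equations and the Willmore energy of embedded tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp lower bound for the Willmore energy of an embedded torus in $\R^3$ in terms of the extremal lengths of its meridian and longitude. It is an equality for the Clifford torus, and it is exact up to an additive constant along tori of arbitrarily large energy. The main steps are a two-sided eigenvalue theorem for the Dirac operator of an embedded surface and a sharp estimate for the Fermi curve of a periodic Dirac operator.
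\end{abstract}
\maketitle

\section{Introduction}

By the generalized Weierstrass representation \cite{Fr,Ta}, a conformal immersion of a Riemann surface $M$ into $\R^3$ with mean curvature $H$ is encoded by a solution of
\begin{equation}\label{1.1}
\D\psi=V\psi,\qquad V=H|\psi|^2 .
\end{equation}
Two conformally invariant integrals come with this equation. One is the area $\int|\psi|^4$, which governs the blow up analysis of Chen, Jost and Wang \cite{CJW}. The other is the Willmore energy
$$W(M)=\int_MV^2=\int_MH^2\,dA .$$
Taimanov proposed to bound $W$ from below on tori through the Floquet spectrum of $\D-V$; see \cite{Ta,GS}. Such an approach needs a way to detect the global shape of the surface in the spectrum, and a sharp inequality leading from the spectrum back to $\|V\|_{L^2}$. This paper supplies both for embedded tori.

To state the result, let $M\subset\R^3$ be a smooth embedded torus. It divides $S^3=\R^3\cup\{\infty\}$ into two compact regions $\Omega_+\subset\R^3$ and $\Omega_-\ni\infty$. Up to orientation and isotopy, there is a unique essential simple closed curve $\gamma_\pm\subset M$ which is null-homologous in $\Omega_\pm$. These two curves are the meridian and the longitude. Let $\ell_\pm$ be the {\it extremal length} of $\gamma_\pm$, that is, the squared length of its geodesic representative in the flat conformal metric of area one. Then $\ell_+\ell_-\ge1$, and the pair $(\ell_+,\ell_-)$ determines the position of $M$ in Teichm\"uller space up to a reflection. We shall prove that
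\begin{equation}\label{1.2}
W(M)\ \ge\ \pi^2\min\Big\{4\ell_+,\ 4\ell_-,\ \ell_++\ell_-+2\sqrt{\ell_+\ell_--1}\Big\}.
\end{equation}
With $\ell:=\min(\ell_+,\ell_-)$, this gives $W\ge2\pi^2\ell$, and
\begin{equation}\label{1.3}
W(M)\ \ge\ 2\pi^2\big(\ell+\sqrt{\ell^2-1}\,\big)\qquad\text{if }\ell\ge1 .
\end{equation}

Two families of examples show that (\ref{1.2}) is sharp. The product tori in $S^3$ with ratio of radii $b$ have $\{\ell_+,\ell_-\}=\{b,1/b\}$ and $W=\pi^2(b+1/b)$. They give equality for $1\le b\le\sqrt3$. At the other end, there are embedded Hopf tori with $\ell\to\infty$ and $W=4\pi^2\ell+O(1)$. For a knotted torus we obtain more: $W$ is at least $4\pi^2$ times the extremal length of the meridian.

Let us compare this with earlier work. The Willmore conjecture $W\ge2\pi^2$ was proved by Marques and Neves \cite{MN}, and a recent preprint \cite{Wn} extends it to tori in any codimension. Bounds that depend on the conformal class were found by Li and Yau \cite{LY} and by Montiel and Ros \cite{MR}. Ndiaye and Sch\"atzle \cite{NS} proved that product tori minimize $W$ in their conformal classes for $b$ close to $1$. Kuwert and Sch\"atzle \cite{KS} showed that a bound $W\le8\pi-\delta$ controls the conformal class. Closest in method is Schmidt's preprint \cite{Sch}, which minimizes $W$ over a moduli space of spectral curves and states lower bounds for all conformal classes that are sharp for the rectangular ones. These results concern immersions and unmarked conformal classes. Larger lower bounds are known to follow from knottedness \cite{LR} or from a large kernel of $\D-V$ \cite{FLPP}. To our knowledge, (\ref{1.2}) is the first inequality by which the Willmore energy constrains the Teichm\"uller class of an embedded torus at every energy level.

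For the proof we twist $\D-H$ by flat bundles. In Section 2 we show that two particular eigenvalues are positive when the bundle extends over $\Omega_+$, and negative when it extends over $\Omega_-$. This builds on Witten's argument \cite{Wi} in the form used for embedded hypersurfaces by Hijazi, Montiel and Zhang \cite{HMZ}. Consequently the real Fermi curve, the set of twists with a kernel, must separate two circles in the torus of flat line bundles, and must do so twice. In Section 3 we show that no potential has a larger Fermi curve than the constant potential of the same $L^2$ norm. Here we borrow three ideas: the Monge--Amp\`ere inequality of Passare and Rullg\aa rd for Ronkin functions \cite{PR}, the parity argument for time reversal invariant operators of Fu, Kane and Mele \cite{FKM}, and J\"orgens' singular solution \cite{Jo} of $\det\nabla^2u=1$, which serves as a barrier. Section 4 combines the two steps, and Section 5 treats knotted tori and prescribed conformal classes.

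We point out two limits of the result. For $\ell<1/2$ the right hand side of (\ref{1.2}) is less than $2\pi^2$, so in that range it does not recover \cite{MN}. Also, we do not classify the cases of equality.

\vskip24pt
\section{Two-sided eigenvalue theorem}

In this section $M\subset\R^3$ is a closed connected embedded surface of any genus. Let $\nu$ be the unit normal pointing out of $\Omega_+$, and normalize $H$ to be $1$ on the unit sphere. The trivial spinor bundle $\C^2$ of $\R^3$ restricts to the spinor bundle of $M$. For a flat unitary bundle $E$ of rank $r$ over $M$, define on sections of $\C^2\otimes E$
\begin{equation}\label{2.1}
B_E\psi:=\sum_{a=1}^2\nu\cdot e_a\cdot\nabla_{e_a}\psi=\D_E\psi-H\psi .
\end{equation}
Here $e_1,e_2$ is an orthonormal tangent frame, the dot is Clifford multiplication in $\R^3$, and $\nabla$ is the flat connection. The operator $\D_E$ is the intrinsic twisted Dirac operator, and the second equality is the spinorial Gauss formula \cite{Fr,HMZ}. The operator $\D_E$ is self-adjoint and anticommutes with $\nu\cdot$. Its kernel has even dimension, because the index of its chiral part vanishes.

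Let $\mathcal A$ be the affine space of operators $\D_E+K$ with $K$ bounded and self-adjoint on $L^2$. By standard perturbation theory, the eigenvalues of $A\in\mathcal A$ can be listed with multiplicity as
$$\cdots\le\lambda_0(A)\le\lambda_1(A)\le\lambda_2(A)\le\cdots$$
so that each $\lambda_j$ is continuous and nondecreasing in $K$. The list is unique up to a shift of the index. We fix the shift by requiring $\lambda_{1-j}(\D_E)=-\lambda_j(\D_E)$. The list $j\mapsto-\lambda_{1-j}(-\nu A\nu^{-1})$ is also continuous in $A$ and agrees with ours at $\D_E$. Hence
\begin{equation}\label{2.2}
\lambda_{1-j}(A)=-\lambda_j(A)\qquad\text{whenever }A\text{ anticommutes with }\nu .
\end{equation}

\head{Theorem 2.1 (Two-sided eigenvalue theorem).} {\it If $E$ extends to a flat unitary bundle over $\Omega_+$ without nonzero parallel sections, then $\lambda_1(B_E)>0$. If $E$ extends to such a bundle over $\Omega_-$, then $\lambda_{2r}(B_E)<0$.}
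\vskip12pt

The proof uses a substitute for the min-max principle. Call an orthogonal projection $Q$ of $L^2$ {\it admissible} if it is a classical pseudodifferential operator of order zero whose principal symbol projects onto the negative eigenspace of the symbol of $\D_E$. Put $T:=(1+\D_E^2)^{1/2}$ and
$$A_Q:=(1-Q)T(1-Q)-QTQ .$$
This operator has the same principal symbol as $\D_E$, so it lies in $\mathcal A$. It is invertible. Let $\iota(Q)$ be the integer $j$ with $\lambda_j(A_Q)<0<\lambda_{j+1}(A_Q)$.

\head{Lemma 2.2.} {\it Let $Q$ be admissible, and write $B=B_E$.

{\rm(a)} If $(B\psi,\psi)<0$ for all smooth $\psi\ne0$ in the range of $Q$, then $\lambda_{\iota(Q)}(B)<0$. If $(B\psi,\psi)>0$ for all smooth $\psi\neq0$ in $\ker Q$, then $\lambda_{\iota(Q)+1}(B)>0$.

{\rm(b)} If $\nu Q\nu^{-1}=1-Q$, then $\iota(Q)=0$.

{\rm(c)} If $P$ is the orthogonal projection onto an $m$-dimensional space of smooth sections in $\ker Q$, then $\iota(Q+P)=\iota(Q)+m$.}

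\pf{Proof of Lemma 2.2.} Say that $A\in\mathcal A$ is {\it adapted} to $Q$ if it commutes with $Q$, is negative definite on the range of $Q$, and is positive definite on $\ker Q$. The segment from such an $A$ to $A_Q$ consists of invertible operators. Therefore $\lambda_{\iota(Q)}(A)<0<\lambda_{\iota(Q)+1}(A)$.

(a) The operator $A:=QBQ+(1-Q)T(1-Q)\in\mathcal A$ is elliptic and commutes with $Q$. Its spectrum is discrete and its eigensections are smooth. So the hypothesis gives $A\le-2\ve$ on the range of $Q$ for some $\ve>0$. The difference $K=B-A$ is bounded and $QKQ=0$. Thus $K\le\ve Q+C(1-Q)$ for a large constant $C$, that is,
$$B\le A':=A+\ve Q+C(1-Q).$$
Since $A'$ is adapted to $Q$, monotonicity gives $\lambda_{\iota(Q)}(B)<0$. The second statement is proved in the same way with the signs reversed.

(b) Since $T$ commutes with $\nu$, the operator $A_Q$ anticommutes with $\nu$. Apply (\ref{2.2}).

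(c) Put $A_t:=-QTQ+tP+(1-Q-P)T(1-Q-P)$. Then $A_1$ is adapted to $Q$ and $A_{-1}$ is adapted to $Q+P$. As $t$ decreases from $1$ to $-1$, exactly $m$ eigenvalues cross zero downwards. \QED

We also need the Calder\'on projection \cite{Se}; see \cite[Sections 5 and 6]{BLZ} for metrics which are not products near the boundary. Let $X$ be a compact connected Riemannian spin manifold with boundary, with outer unit normal $n$ and a flat unitary bundle. Let $\mathcal H$ be the $L^2$ closure of the boundary values of smooth twisted harmonic spinors on $X$. The facts we use are the following.
\begin{itemize}
\item $n\cdot\mathcal H=\mathcal H^\perp$.
\item Every smooth element of $\mathcal H$ is the boundary value of a smooth harmonic spinor.
\item The orthogonal projection onto $\mathcal H$ is a classical pseudodifferential operator of order zero. Its principal symbol projects onto the positive eigenspace of the symbol of $\sum n\cdot e_a\cdot\nabla_{e_a}$.
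\end{itemize}

\pf{Proof of Theorem 2.1.} Let $\bar D$ be the Euclidean Dirac operator twisted by the extension of $E$. If $\bar D\psi=0$, then $\nabla^*\nabla\psi=0$, and $\nabla_\nu\psi=B_E\psi$ along $M$ by (\ref{2.1}). Green's formula gives
\begin{equation}\label{2.3}
\int_M\la B_E\psi,\psi\ra=\pm\int_{\Omega_\pm}|\nabla\psi|^2 .
\end{equation}
On $\Omega_-$ this holds provided that $\psi=O(1)$ and $\nabla\psi=O(|x|^{-3})$ at infinity. As there are no parallel sections, the right hand side vanishes only for $\psi=0$.

For $\Omega_+$, let $Q$ be the orthogonal projection onto $\mathcal H^\perp$. It is admissible and $\iota(Q)=0$ by Lemma 2.2(b). Now (\ref{2.3}) and Lemma 2.2(a) give $\lambda_1(B_E)>0$.

On $\Omega_-$ choose a smooth metric $\rho^2|dx|^2$ with $\rho=1$ near $M$ and $\rho=|x|^{-2}$ near $\infty$. Let $\tilde D$ be its twisted Dirac operator. By conformal covariance, $\bar D(\rho\phi)=\rho^2\tilde D\phi$. So smooth solutions of $\tilde D\phi=0$ give Euclidean harmonic spinors of size $O(|x|^{-2})$ with the same boundary values. Near $\infty$ the flat bundle is trivial and the components of these spinors are harmonic functions, so their derivatives are $O(|x|^{-3})$. The outer normal of $\Omega_-$ is $-\nu$. Hence the projection $Q$ onto $\mathcal H$ is admissible, and $\iota(Q)=0$.

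Next we add the solutions which do not decay. The Dirichlet problem for $\tilde D^2$ on $\Omega_-$ is uniquely solvable. Indeed, an element of its kernel satisfies $\tilde D\phi=0$ and has zero boundary values, so it vanishes by (\ref{2.3}). Therefore $\tilde D$ is surjective on smooth sections. Let $\psi_0\in\C^2\otimes\C^r$ be constant near $\infty$, and let $\eta$ be a cut-off function supported there and equal to $1$ for large $|x|$. Then $\bar D(\eta\psi_0)$ has compact support in $\R^3$, and we can solve $\bar D(\rho\phi)=\bar D(\eta\psi_0)$ with $\phi$ smooth on $\Omega_-$. This gives a harmonic spinor
$$\psi=\eta\psi_0-\rho\phi=\psi_0+O(|x|^{-2}).$$
Formula (\ref{2.3}) applies to all harmonic spinors with this behaviour, and shows that they are determined by their boundary values. These boundary values are therefore exactly the smooth elements of the range of $Q+P$, where $P$ is as in Lemma 2.2(c) with $m=2r$. Thus $\iota(Q+P)=2r$, and (\ref{2.3}) and Lemma 2.2(a) give $\lambda_{2r}(B_E)<0$. \QED

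\vskip24pt
\section{Fermi curve estimate}

We now leave surfaces aside and study (\ref{1.1}) for an arbitrary real potential. Let $\R^2/\Lambda$ be a flat torus of area one. Its dual lattice $\Gamma=\{\xi:\xi\cdot\Lambda\subset2\pi\Z\}$ has covolume $4\pi^2$. Let $V$ be a smooth real function on the torus, with Fourier coefficients $\hat V(\xi)$ and $L^2$ norm $\|V\|$. For $z\in\C^2$ write $z=k+ip$ with $k,p\in\R^2$, and put $z_\pm=z_1\pm iz_2$. On periodic $\C^2$-valued functions consider
$$D(z):=\begin{pmatrix}-V&P_-\\ P_+&-V\end{pmatrix},\qquad P_\pm e^{i\xi\cdot x}=(\xi+z)_\pm\,e^{i\xi\cdot x}.$$
For $z=k$ real, this is $\D-V$ twisted by the flat connection $d+ik\cdot dx$. For $v\in\Gamma\setminus\{0\}$ put
$$Z(k,v):=\sum_{0\le\theta<1}\dim\ker D(k+\theta v).$$
This counts the intersections of the real Fermi curve with a closed geodesic of $\R^2/\Gamma$.

\head{Theorem 3.1 (Fermi curve estimate).} {\it For every smooth real $V$ and every $v\in\Gamma\setminus\{0\}$,}
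\begin{equation}\label{3.1}
\frac1{4\pi^2}\int_{\R^2/\Gamma}Z(k,v)\,dk\ \le\ \frac{|v|\,\|V\|}{\pi^2}.
\end{equation}
\vskip6pt

For constant $V$ the Fermi curve is the circle $|k|=|V|$ modulo $\Gamma$, and (\ref{3.1}) is an equality.

The first step is to construct a determinant for $D(z)$. Let $\vartheta$ be the Weierstrass $\sigma$-function of the lattice $\{\xi_+:\xi\in\Gamma\}$, multiplied by the Gaussian for which
$$\vartheta(u+\omega)=\pm\vartheta(u)\,e^{\bar\omega(u+\omega/2)/4\pi}\qquad\text{for all periods }\omega .$$
It is odd, has simple zeros exactly at the periods, and $|\vartheta(u)|e^{-|u|^2/8\pi}$ is periodic. Define the entire function
$$F_0(z):=\vartheta(z_+)\,\overline{\vartheta(\overline{z_-})}\;e^{-z_+z_-/4\pi}.$$
It is $\Gamma$-periodic, satisfies $F_0(-\bar z)=\overline{F_0(z)}$, and its divisor is the sum of the lines $(\xi+z)_\pm=0$, $\xi\in\Gamma$. Since $|z_+-\overline{z_-}|=2|p|$,
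\begin{equation}\label{3.2}
\log|F_0(k+ip)|\le\frac{|p|^2}{2\pi}+C .
\end{equation}

\head{Lemma 3.2.} {\it There is an entire function $F\not\equiv0$ on $\C^2$ with the following properties.

{\rm(i)} $F$ is $\Gamma$-periodic and $F(-\bar z)=\overline{F(z)}$.

{\rm(ii)} If $k\in\frac12\Gamma$ and $F_0(k+ip)\ne0$, then $F(k+ip)/F_0(k+ip)\ge0$.

{\rm(iii)} If $F_0(z)\neq0$, then $F$ vanishes at $z$ to order at least $\dim\ker D(z)$.

{\rm(iv)} There is a constant $C$ such that for all $k,p$}
$$\log|F(k+ip)|\le\frac{|p|^2}{2\pi}+\frac{\|V\|^2}{2\pi}\log(1+|p|)+C .$$

\pf{Proof of Lemma 3.2.} Fix $a\in\R^2$ and let $X=\{\xi\in\Gamma:|\xi+a|\le\rho\}$. A superscript $X$ denotes compression to the Fourier modes in $X$, and $D_0$ denotes the operator with $V=0$. The function
$$F^X(z):=\rho^{\|V\|^2/2\pi}\,F_0(z)\,\frac{\det D^X(z)}{\det D_0^X(z)}$$
is entire, since the denominator divides $F_0$. We show that it converges as $\rho\to\infty$.

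Let $2\delta$ be the length of a shortest vector of $\Gamma$, and let $U$ be the set where $|(\xi+z)_\pm|\ge\delta$ for all $\xi\in\Gamma$ and both signs. Where $F_0\neq0$, put $G_\pm=P_\pm^{-1}$, $R=VG_+VG_-$ and $R_X=V^XG_+V^XG_-$. Then
$$\frac{\det D^X}{\det D_0^X}=\det(1-R_X)=e^{-\operatorname{tr}R_X}\,{\det}_2(1-R_X),$$
where $\det_2$ is the regularized determinant for Hilbert--Schmidt operators \cite{Si}. The operators $G_\pm$ lie in the Schatten class of order $4$, with norms bounded on $U$. Hence $R_X\to R$ in Hilbert--Schmidt norm, locally uniformly on $\{F_0\ne0\}$, and $\det_2(1-R)$ is bounded on $U$.

For the trace we have
\begin{equation}\label{3.3}
\operatorname{tr}R_X=\sum_{\zeta\in\Gamma}|\hat V(\zeta)|^2\sum_{\xi\in X\cap(X-\zeta)}\frac1{u(\bar u+w)},
\end{equation}
where $u=(\xi+z)_+$ and $w=\zeta_-+2ip_-$, so that $|w|\le|\zeta|+2|p|$. The estimates which follow are uniform on $U$ and on compact subsets of $\{F_0\ne0\}$. The terms with $|u|\le2|w|+1$ have a bounded absolute sum, because one of the two factors in the denominator is at least a constant times $1+|w|$. For $|u|>2|w|+1$ the term equals $|u|^{-2}+O(|w||u|^{-3})$. Moreover, for $1\le\rho_0\le\rho$,
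$$\sum_{\rho_0<|u|\le\rho}|u|^{-2}=\frac1{2\pi}\log\frac\rho{\rho_0}+O(1/\rho_0).$$
It follows that for $\rho\ge2|w|+1$
\begin{equation}\label{3.4}
\sum_{|u|\le\rho}\frac1{u(\bar u+w)}=\frac{\log\rho}{2\pi}+S_\zeta(z)+O\Big(\frac{1+|w|}\rho\Big),
\end{equation}
where
\begin{equation}\label{3.5}
S_\zeta(z)=-\frac1{2\pi}\log(1+2|w|)+O(1).
\end{equation}
Let $z$ stay in a compact subset of $\{F_0\neq0\}$. For $|\zeta|\le\sqrt\rho$, the inner sum in (\ref{3.3}) differs from the sum in (\ref{3.4}) by $O(\rho^{3/2})$ terms of size $O(\rho^{-2})$. For $|\zeta|>\sqrt\rho$, it is $O(\log\rho)$ by the Cauchy--Schwarz inequality, while $\hat V$ decays rapidly. Therefore $F^X$ converges locally uniformly on $\{F_0\ne0\}$ to
\begin{equation}\label{3.6}
F:=F_0\,\exp\Big(-\sum_\zeta|\hat V(\zeta)|^2S_\zeta\Big)\,{\det}_2(1-R),
\end{equation}
which does not depend on $a$. By (\ref{3.2}) and (\ref{3.5}), the bound (iv) holds on $U$.

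In the coordinates $(z_+,z_-)$, every point of $\C^2$ lies in a closed bidisc with radii $0$ or $\delta$ whose distinguished boundary is contained in $U$. By the maximum principle, $F^X$ converges locally uniformly on all of $\C^2$, so $F$ is entire. On such a bidisc $|p|^2$ differs by $O(1)$ from an affine function of $p$, which is pluriharmonic. So the maximum principle also extends (iv) to $\C^2$.

Periodicity follows because translating $z$ by a lattice vector only changes $a$. Let $J(\psi_1,\psi_2)=(\bar\psi_2,-\bar\psi_1)$. Then $JD(z)J^{-1}=D(-\bar z)$, and $J$ replaces $a$ by $-a$. This proves (i). If $k\in\frac12\Gamma$, take $a=k$. The antilinear map $e^{-2ik\cdot x}J$ has square $-1$, preserves the modes in $X$, and commutes with $D^X(k+ip)$ and $D^X_0(k+ip)$. A complex matrix commuting with a quaternionic structure has nonnegative determinant. This proves (ii).

For (iii), the map $\psi\mapsto P_-\psi_2$ identifies $\ker D(z)$ with $\ker(1-R(z))$. Let $m$ be its dimension. Let $K$ map this kernel isomorphically onto a complement of the range of $1-R(z)$ and vanish on its orthogonal complement. Near $z$,
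$$1-R=(1-R+K)\big(1-(1-R+K)^{-1}K\big).$$
So $\det_2(1-R)$ is a nonvanishing function times the determinant of a holomorphic $m\times m$ matrix which is zero at $z$. This gives (iii).

Finally, start from a point of $U$, keep $z_+$ fixed, and translate $z_-$ to infinity by the numbers $\xi_-$. Then $G_+$ is a fixed compact operator and $G_-^*\to0$ strongly, so $\|R\|\to0$. By (\ref{3.6}), $F\not\equiv0$. \QED

The next lemma is topological. It rests on the sign condition (ii).

\head{Lemma 3.3.} {\it For almost every $p\in\R^2$, the function $k\mapsto F(k+ip)$ has at least two distinct zeros in $\R^2/\Gamma$.}

\pf{Proof of Lemma 3.3.} Let $(s,t)$ be the coordinates of $k$ in a basis of $\Gamma$. For almost every $p$, the function $F(\cdot+ip)$ is nonzero on $\frac12\Gamma$, and $F_0(\cdot+ip)$ has no zero on the circles $t=0$ and $t=\frac12$. Fix such a $p$.

Let $f$ be either of these two functions. It satisfies $f(-k)=\overline{f(k)}$. So it is real at the four points of $\frac12\Gamma/\Gamma$. If it has no zero on the circle $t=t_0$, where $t_0\in\{0,\frac12\}$, then its argument changes by the same amount along the two halves of that circle. Its winding number $n(t_0)$ therefore satisfies
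$$(-1)^{n(t_0)}=\operatorname{sign}\big(f(0,t_0)f(\tfrac12,t_0)\big).$$
The function $F_0(\cdot+ip)$ has exactly two zeros, given by $k_+=\pm ip_+$ modulo the lattice. Both are nondegenerate, and exactly one lies in $0<t<\frac12$. So its two winding numbers differ by $1$, and the product of its four real values is negative. By (ii) the same is true of the product for $F$. If $F(\cdot+ip)$ had no zero, its two winding numbers would agree and this product would be positive. Hence there is a zero $k\notin\frac12\Gamma$, and $-k$ is a second one. \QED

We pass to the Ronkin function
$$N(p):=\frac1{4\pi}\int_{\R^2/\Gamma}\log|F(k+ip)|\,dk .$$
As a function on $\C^2$ it is plurisubharmonic, independent of $k$, and not identically $-\infty$. It is therefore a finite convex function of $p$. By (iv),
\begin{equation}\label{3.7}
N(p)\le\frac{|p|^2}2+\frac{\|V\|^2}2\log(1+|p|)+C .
\end{equation}
The following is the argument of \cite{PR} in linearized form.

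\head{Lemma 3.4.} {\it For every constant positive definite symmetric matrix $A$ with $\det A=1$, one has $\operatorname{tr}(A\nabla^2N)\ge2$ in the sense of distributions.}

\pf{Proof of Lemma 3.4.} After a real unimodular change of the variable $z$, we may take $A$ to be the identity. Let $\mathcal C$ be the curve $\{F=0\}$ in $\C^2/\Gamma$. By the Poincar\'e--Lelong formula, the Laplacian of $\log|F|$ in the four variables $(k,p)$ is at least $2\pi$ times the area measure $d\sigma$ of $\mathcal C$. On a complex line with unit tangent vector $(c_1,c_2)$,
$$|dp_1\wedge dp_2|\le|c_1||c_2|\,d\sigma\le\tfrac12\,d\sigma .$$
So for a test function $\varphi(p)\ge0$, the area formula and Lemma 3.3 give
$$\int_{\R^2}N\Delta\varphi\,dp\ \ge\ \frac12\int_{\mathcal C}\varphi\,d\sigma\ \ge\ \int_{\mathcal C}\varphi\,|dp_1\wedge dp_2|\ \ge\ 2\int_{\R^2}\varphi\,dp .$$
\QED

\pf{Proof of Theorem 3.1.} Fix $\mu>\|V\|$ and consider J\"orgens' function
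$$\Phi(p):=\int_0^{|p|}\sqrt{t^2+\mu^2}\,dt=\frac{|p|^2}2+\frac{\mu^2}2\log(1+|p|)+O(1).$$
Away from the origin it is smooth and convex, and $\det\nabla^2\Phi=1$. Let $N_\ve$ be a radial mollification of $N$. It still satisfies (\ref{3.7}) with some constant, so $N_\ve-\Phi\to-\infty$ at infinity. It also satisfies the inequality of Lemma 3.4 at every point and for every $A$. Taking $A=(\nabla^2\Phi(p))^{-1}$ at the point $p$, we obtain
$$\operatorname{tr}\big((\nabla^2\Phi)^{-1}\nabla^2(N_\ve-\Phi)\big)\ge0\qquad\text{on }\R^2\setminus\{0\}.$$
The maximum principle on annuli exhausting $\R^2\setminus\{0\}$ gives $N_\ve-\Phi\le N_\ve(0)$. Letting $\ve\to0$,
\begin{equation}\label{3.8}
N(p)-N(0)\le\Phi(p)\qquad\text{for all }p .
\end{equation}

The real zeros of $F_0$ are the points of $\Gamma$. For almost every $k$, the line $k+\R v$ avoids them and $F(k)\ne0$. For such $k$, the entire $1$-periodic function $g(\theta)=F(k+\theta v)$ has at least $Z(k,v)$ real zeros per period, counted with multiplicity, by (iii). Put $m(y)=\int_0^1\log|g(x+iy)|\,dx$. Jensen's formula in the variable $e^{2\pi i\theta}$ gives
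$$m(y)+m(-y)-2m(0)\ge2\pi y\,Z(k,v),\qquad y>0 .$$
The average of $m(y)$ over $k$ is $N(yv)/\pi$. Denote the left hand side of (\ref{3.1}) by $\bar Z$. Averaging and using (\ref{3.8}), we find
$$2\pi^2y\bar Z\le N(yv)+N(-yv)-2N(0)\le2\Phi(yv).$$
Divide by $y$ and let $y\to0$. This gives $\pi^2\bar Z\le\mu|v|$ for every $\mu>\|V\|$. \QED

\noindent{\bf Remark.} The directions of $\Gamma$ are dense. Averaging (\ref{3.1}) over all directions shows that the real Fermi curve in $\R^2/\Gamma$ has length at most $2\pi\|V\|$, with equality for constant potentials.

\vskip24pt
\section{Willmore inequality for embedded tori}

We return to an embedded torus $M$ and identify it conformally with $\R^2/\Lambda$ of area one, with induced metric $e^{2u}|dx|^2$. Harmonic $1$-forms are constant vectors $k\in\R^2$, their $L^2$ norm is $|k|$, and $\Gamma=2\pi H^1(M;\Z)$. By the Mayer--Vietoris sequence and Alexander duality,
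$$H^1(M;\Z)=H^1(\Omega_+;\Z)\oplus H^1(\Omega_-;\Z)=\Z\alpha_+\oplus\Z\alpha_- .$$
The class $\alpha_\pm$ is Poincar\'e dual to $\gamma_\pm$. Since $\alpha_+,\alpha_-$ is a basis,
\begin{equation}\label{4.1}
|\alpha_\pm|^2=\ell_\pm,\qquad |\alpha_+\cdot\alpha_-|=\sqrt{\ell_+\ell_--1}.
\end{equation}

\head{Theorem 4.1 (Willmore inequality).} {\it Every smooth embedded torus $M\subset\R^3$ satisfies}
$$W(M)\ge\pi^2\min\Big\{4\ell_+,\ 4\ell_-,\ \ell_++\ell_-+2\sqrt{\ell_+\ell_--1}\Big\}.$$

\pf{Proof.} For $k=2\pi(s\alpha_++t\alpha_-)$, let $L_k$ be the trivial line bundle with connection $d+ik\cdot dx$. Put $\lambda_j(s,t):=\lambda_j(B_{L_k})$. These functions are $\Z^2$-periodic. They are also continuous. Indeed, the operators $\D_{L_k}$ lie in a single affine space $\mathcal A$ and anticommute with $\nu$, so by (\ref{2.2}) they all induce the same labelling of eigenvalues.

If $t\in\Z$ and $s\notin\Z$, then $L_k$ is nontrivial and extends flatly over $\Omega_+$. If $s\in\Z$ and $t\notin\Z$, it is nontrivial and extends flatly over $\Omega_-$. Theorem 2.1 and continuity give, for $j=1,2$,
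\begin{equation}\label{4.2}
\lambda_j>0\ \text{ on }\{t\in\Z,\ s\notin\Z\},\qquad \lambda_j\le0\ \text{ on }\{s\in\Z\}.
\end{equation}

We claim that for each $j\in\{1,2\}$ at least one of the following holds for all $m\in\Z$.
\begin{itemize}
\item[(A)] Every segment from $\{s=m\}$ to $\{s=m+1\}$ which avoids $\Z^2$ contains a point where $\lambda_j>0$.
\item[(B)] Every segment from $\{t=m\}$ to $\{t=m+1\}$ contains a point where $\lambda_j\le0$.
\end{itemize}
Suppose that (B) fails. Then some segment from $\{t=0\}$ to $\{t=1\}$ lies in $\{\lambda_j>0\}$. By (\ref{4.2}) it does not meet $\{s\in\Z\}$, so we may translate it into the strip $0<s<1$. Join its vertical integer translates by pieces of the lines $t\in\Z$. This gives a curve in the strip, running from $t=-\infty$ to $t=+\infty$, on which $\lambda_j>0$. Every segment crossing the strip meets this curve, so (A) holds.

Let $n\in\{0,1,2\}$ be the number of indices $j$ for which (A) holds. Take nonzero integers $a,b$, put $v=2\pi(a\alpha_++b\alpha_-)$, and consider a closed geodesic $k+\theta v$, $\theta\in\R/\Z$, which avoids $\Gamma$. It crosses $\{s\in\Z\}$ exactly $|a|$ times and $\{t\in\Z\}$ exactly $|b|$ times. In case (A), it therefore carries $2|a|$ cyclically ordered points at which $\lambda_j$ is alternately positive and nonpositive. In case (B) it carries $2|b|$ such points. For all small $\ve>0$, the function $\lambda_j$ takes the value $\ve$ between any two consecutive ones. Hence
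\begin{equation}\label{4.3}
\liminf_{\ve\to0^+}\sum_{0\le\theta<1}\dim\ker(B_{L_{k+\theta v}}-\ve)\ \ge\ 2n|a|+2(2-n)|b| .
\end{equation}

By conformal covariance, multiplication by $e^{u/2}$ identifies $\ker(B_{L_k}-\ve)$ with $\ker D(k+k_0)$ for the potential $V_\ve=(H+\ve)e^u$. Here the fixed vector $k_0\in\frac12\Gamma$ accounts for the spin structure. Moreover $\|V_\ve\|^2\to W(M)$ as $\ve\to0$. Theorem 3.1, Fatou's lemma and (\ref{4.3}) yield
$$\pi\big(n|a|+(2-n)|b|\big)\le\sqrt{W(M)}\;|a\alpha_++b\alpha_-| .$$
By homogeneity and density this holds for all real $a,b$. The Gram matrix of $\alpha_+,\alpha_-$ has determinant one. Maximizing over $(a,b)$ with the help of (\ref{4.1}), we get
\begin{equation}\label{4.4}
W(M)\ge\pi^2\Big(n^2\ell_-+(2-n)^2\ell_++2n(2-n)\sqrt{\ell_+\ell_--1}\Big).
\end{equation}
The three values of $n$ give the three terms of the theorem. \QED

Equality for product tori was noted in the introduction. The next examples show that the inequality stays accurate at high energy.

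\head{Proposition 4.2.} {\it There are embedded tori $M_n\subset\R^3$ and a constant $C$ such that $\ell(M_n)\to\infty$ and $W(M_n)\le4\pi^2\ell(M_n)+C$. Along this sequence, the two sides of {\rm(\ref{1.3})} differ by a bounded amount.}

\pf{Proof.} Let $c$ be a smooth simple closed curve on the unit sphere $S^2$, with length $L$, geodesic curvature $\kappa$ and enclosed area $A$. By Pinkall \cite{Pi}, its preimage under the Hopf map is an embedded flat torus in $S^3$ with lattice generated by the fibre $(2\pi,0)$ and by $(A/2,L/2)$. Its stereographic image has energy $W=\pi\int_c(1+\kappa^2)$. Both sides of this torus are solid tori whose homology is generated by the fibre. So $\gamma_\pm$ is not a multiple of the fibre, and
$$\ell_\pm\ge\frac{(L/2)^2}{\pi L}=\frac L{4\pi},\qquad W\le4\pi^2\ell+\pi\int_c\kappa^2 .$$
It remains to find such curves with $L\to\infty$ and $\int\kappa^2$ bounded. Take the spiral whose latitude at longitude $\theta\in[-2\pi n,2\pi n]$ is $\sinh\theta/(2\sinh2\pi n)$, together with its rotation by $\pi$ about the polar axis. The two spirals are disjoint, since they meet each parallel at opposite longitudes. Their curvature is $O(e^{|\theta|-2\pi n})$. They end at latitudes $\pm\frac12$, where they converge smoothly, as $n\to\infty$, to arcs transversal to the parallels. So their ends can be joined inside the two polar caps by arcs of bounded length and curvature. \QED

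\vskip24pt
\section{Knotted tori and prescribed conformal classes}

If $M$ is knotted, it bounds a solid torus on exactly one side in $S^3$, and the other side is the exterior of a nontrivial knot. The exterior carries many more flat bundles, and these decide the alternative in the proof of Theorem 4.1. We use the following theorem of Zentner \cite[Theorem 7.1]{Ze}. For a nontrivial knot, consider the points $(s,t)$ of the cylinder $[0,\frac12]\times\R/\Z$ for which some representation of the knot group in $SU(2)$ sends the meridian to ${\rm diag}(e^{2\pi is},e^{-2\pi is})$ and the longitude to ${\rm diag}(e^{2\pi it},e^{-2\pi it})$. This set contains a closed curve which is homologically nontrivial in the cylinder.

\head{Corollary 5.1.} {\it Let $M$ be a knotted embedded torus, and let $\ell_{\rm mer}$ be the extremal length of the meridian of the solid torus it bounds. Then}
$$W(M)\ge4\pi^2\,\ell_{\rm mer}.$$

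\pf{Proof.} Both sides are M\"obius invariant, so we may assume that $\Omega_+$ is the knot exterior. Then $\ell_{\rm mer}=\ell_-$. With suitable signs for $\alpha_\pm$, the holonomies of $L_k$ along the meridian and the longitude are $e^{2\pi is}$ and $e^{2\pi it}$. Zentner's curve lifts to a curve in the strip $0\le s\le\frac12$ which runs from $t=-\infty$ to $t=+\infty$. At each of its points outside $\Z^2$, the bundle $E=L_k\oplus L_{-k}$ extends flatly over $\Omega_+$ and has no nonzero parallel section. So $\lambda_1(B_E)>0$ by Theorem 2.1.

The quaternionic structure of the spinor bundle intertwines $\D_{L_k}-\sigma H$ with $\D_{L_{-k}}-\sigma H$ for all real $\sigma$. Following the eigenvalues from $\sigma=0$ to $\sigma=1$, we get
$$\lambda_{2j-1}(B_E)=\lambda_{2j}(B_E)=\lambda_j(s,t).$$
Thus $\lambda_2(s,t)\ge\lambda_1(s,t)>0$ on the lifted curve outside $\Z^2$. Hence (A) holds for both $j=1$ and $j=2$, and (\ref{4.4}) applies with $n=2$. \QED

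Forgetting the marking, we obtain a bound which depends only on the Riemann surface.

\head{Corollary 5.2.} {\it Let $\tau=a+ib$ with $0\le a\le\frac12$, $b>0$ and $|\tau|\ge1$. Every conformal embedding of $\C/(\Z+\tau\Z)$ in $\R^3$ satisfies}
\begin{equation}\label{5.1}
W\ge\frac{\pi^2}b\min\big\{4,\ |1+\tau|^2\big\}.
\end{equation}
{\it In particular, every conformal embedding of the hexagonal torus has $W\ge2\sqrt3\,\pi^2>10\pi$.}

\pf{Proof.} The successive minima of the lattice are $1$ and $|\tau|$. So the smaller of $\ell_\pm$ is at least $1/b$, and the larger is at least $|\tau|^2/b$. The bound of Theorem 4.1 is nondecreasing in $\ell_+$ and $\ell_-$, and at these values it equals the right hand side of (\ref{5.1}). \QED

\noindent{\bf Remark.} An immersion which is not an embedding has $W\ge8\pi$ by \cite{LY}. So every conformal immersion has energy at least the smaller of $8\pi$ and the right hand side of (\ref{5.1}). For $a=0$ and $1\le b\le\sqrt3$ this is $\pi^2(b+1/b)$. It is the value predicted for these classes by the two-lobe conjecture \cite{HP}; compare \cite{Sch,NS}.

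\begin{thebibliography}{FLPP}

\bibitem[BLZ]{BLZ} B. Boo\ss-Bavnbek, M. Lesch and C. Zhu, The Calder\'on projection: new definition and applications, J. Geom. Phys. 59 (2009), 784--826.

\bibitem[CJW]{CJW} Q. Chen, J. Jost and G. Wang, Nonlinear Dirac equations on Riemann surfaces, Ann. Global Anal. Geom. 33 (2008), 253--270.

\bibitem[FLPP]{FLPP} D. Ferus, K. Leschke, F. Pedit and U. Pinkall, Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue estimates and energy estimates of harmonic 2-tori, Invent. Math. 146 (2001), 507--593.

\bibitem[Fr]{Fr} T. Friedrich, On the spinor representation of surfaces in Euclidean 3-space, J. Geom. Phys. 28 (1998), 143--157.

\bibitem[FKM]{FKM} L. Fu, C. L. Kane and E. J. Mele, Topological insulators in three dimensions, Phys. Rev. Lett. 98 (2007), 106803.

\bibitem[GS]{GS} P. G. Grinevich and M. U. Schmidt, Conformal invariant functionals of immersions of tori into $\R^3$, J. Geom. Phys. 26 (1998), 51--78.

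\bibitem[HP]{HP} L. Heller and F. Pedit, Towards a constrained Willmore conjecture, in: Willmore Energy and Willmore Conjecture, CRC Press, 2017.

\bibitem[HMZ]{HMZ} O. Hijazi, S. Montiel and X. Zhang, Dirac operator on embedded hypersurfaces, Math. Res. Lett. 8 (2001), 195--208.

\bibitem[Jo]{Jo} K. J\"orgens, Harmonische Abbildungen und die Differentialgleichung $rt-s^2=1$, Math. Ann. 129 (1955), 330--344.

\bibitem[KS]{KS} E. Kuwert and R. Sch\"atzle, Closed surfaces with bounds on their Willmore energy, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012), 605--634.

\bibitem[LR]{LR} R. Langevin and H. Rosenberg, On curvature integrals and knots, Topology 15 (1976), 405--416.

\bibitem[LY]{LY} P. Li and S.-T. Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, Invent. Math. 69 (1982), 269--291.

\bibitem[MN]{MN} F. C. Marques and A. Neves, Min-max theory and the Willmore conjecture, Ann. of Math. 179 (2014), 683--782.

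\bibitem[MR]{MR} S. Montiel and A. Ros, Minimal immersions of surfaces by the first eigenfunctions and conformal area, Invent. Math. 83 (1986), 153--166.

\bibitem[NS]{NS} C. B. Ndiaye and R. Sch\"atzle, Explicit conformally constrained Willmore minimizers in arbitrary codimension, Calc. Var. Partial Differential Equations 51 (2014), 291--314.

\bibitem[PR]{PR} M. Passare and H. Rullg\aa rd, Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope, Duke Math. J. 121 (2004), 481--507.

\bibitem[Pi]{Pi} U. Pinkall, Hopf tori in $S^3$, Invent. Math. 81 (1985), 379--386.

\bibitem[Sch]{Sch} M. U. Schmidt, A proof of the Willmore conjecture, preprint, arXiv:math/0203224.

\bibitem[Se]{Se} R. T. Seeley, Singular integrals and boundary value problems, Amer. J. Math. 88 (1966), 781--809.

\bibitem[Si]{Si} B. Simon, Trace Ideals and Their Applications, 2nd ed., Amer. Math. Soc., 2005.

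\bibitem[Ta]{Ta} I. A. Taimanov, Two-dimensional Dirac operator and the theory of surfaces, Russian Math. Surveys 61 (2006), 79--159.

\bibitem[Wi]{Wi} E. Witten, A new proof of the positive energy theorem, Comm. Math. Phys. 80 (1981), 381--402.

\bibitem[Wn]{Wn} The Willmore conjecture for $2$-tori in the $n$-sphere, preprint, arXiv:2612.14351.

\bibitem[Ze]{Ze} R. Zentner, Integer homology 3-spheres admit irreducible representations in ${\rm SL}(2,\C)$, Duke Math. J. 167 (2018), 1643--1712.

\end{thebibliography}

\end{document}
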